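\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\Sl}{\mathcal S}
\newcommand{\D}{\mathcal D}
\newcommand{\df}{\operatorname{def}}

\title{Moment Matching and a Barrier Beyond Parity\\ for the Weighted Sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much can be learned about almost primes from the divisor statistics of a sequence. Let $\Lambda_r$ be the supremum of the exponents $g$ for which every sequence with level of distribution $D$, supported on squarefree integers up to $D^g$, must contain an integer with at most $r$ prime factors. Greaves proved that $\Lambda_r>r-1/8$, and Selberg's parity example gives $\Lambda_r\le r$. A long-standing question about the weighted linear sieve is whether $\Lambda_r=r$.

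We answer this question negatively for every $r\ge2$: there is an absolute constant $\delta_0>0$ such that $\Lambda_r\le r-\delta_0$. In particular, for some fixed $\vartheta>1/2$, a sequence of integers up to $X$ can have level of distribution $X^\vartheta$ although all of its members have at least three prime factors. The proof treats divisor statistics as moments of a random partition and finds a moment-equivalent law that avoids all partitions with fewer than three parts.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many results on almost primes use only two facts about a sequence: its members are at most $D^g$, and the proportion divisible by $d$ is known, on average, for $d\le D$. A weighted sieve turns these facts into a member with at most $r$ prime factors, provided that $g$ is below a threshold $\Lambda_r$. Every improvement of the threshold applies at once to polynomial values, short intervals, shifted primes, and many other sequences \cite{HR,Greaves,FI}.

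The parity phenomenon limits this threshold. Take the squarefree integers slightly larger than $D$ with an even number of prime factors, and multiply them by $r-1$ primes just above $D$. The products have size about $D^r$ and at least $r+1$ prime factors, so $\Lambda_r\le r$. Successive refinements of the weights have come close to this bound. We ask whether it can be reached, that is, whether parity is the only obstruction.

Divisor statistics are mixed moments of the indicators $\mathbf 1_{p\mid n}$, so this is a question about moment ambiguity. Cristi, Russo, and Zhang \cite{CRZ} prove impossibility results in stochastic optimization by matching moments while controlling where the mass lies. We prove a result of the same kind for the weighted sieve.

\subsection{Our Contributions and Technical Summary}

We encode an integer by the multiset of its logarithmic prime sizes, in units where $D$ has size $M$.

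\paragraph{Key Constructions.}
\begin{enumerate}[label=(\Alph*),leftmargin=*]
\item \underline{\emph{Three-part separator}} (\textbf{Theorem~\ref{thm:separator}}). There is a law with exactly the expected moments up to level $M$ under which every multiset has at least three parts and total size at most $(2-\delta)M$. The constant $\delta>0$ does not depend on $M$.
\item \underline{\emph{Rigidity of optimal upper-bound sieves}} (\textbf{Proposition~\ref{prop:rigid}}). An upper-bound sieve of level $s$ that is exact on the parity example gives average weight $o(t/s)$ to a single part of size $t$, as $t/s\to0$. The proof applies first and second differences on many widely separated scales.
\end{enumerate}

\paragraph{Main Results.}
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item \underline{\emph{The weighted sieve}} (\textbf{Theorem~\ref{thm:main}}). For an absolute $\delta_0>0$ and all $r\ge2$, we have $\Lambda_r\le r-\delta_0$.
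\item \underline{\emph{Two prime factors}} (\textbf{Corollary~\ref{cor:half}}). An exponent of distribution slightly above $1/2$ does not force a member with at most two prime factors.
\end{enumerate}

\paragraph{Why the parity bound cannot be reached.}
If the separator did not exist, duality would give a sieve that is almost exact on the parity example. Let $w(t)$ be its value on a single part $t$. Testing it on $\{t,M-t/2,M-t/2\}$ gives roughly $w(t)\le2w(t/2)$, so $w$ is at least linear near zero. On the other hand, the decrease of the sieve when one large part is added is itself an almost optimal upper-bound sieve, and its value on $\{t\}$ is at least $w(t)$. Rigidity then makes $w$ sublinear, a contradiction.

\subsection{Related Work}

\paragraph{Weighted sieves.}
Following Kuhn's introduction of weights, Richert \cite{Richert} proved $\Lambda_r\ge r+1-\log(4/(1+3^{-r}))/\log3$. Further progress is due to Laborde \cite{Laborde}, Greaves \cite{Greaves82,Greaves86}, and Halberstam and Richert \cite{HR85}. Greaves's bounds give $\Lambda_2>2-0.045$ and $\Lambda_r>r-0.125$ for all $r\ge2$. See \cite[Chapter~5]{Greaves} and \cite[Chapter~25]{FI} for accounts of the problem. To our knowledge, the parity bound $\Lambda_r\le r$ had not been improved for any $r\ge2$. Arguments based on switching, such as Chen's \cite{Chen}, use information about a second sequence and are not constrained by our result.

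\paragraph{Extremal sequences.}
The parity example and the duality between sieves and extremal sequences go back to Selberg \cite{Selberg}; see also Hildebrand \cite{Hildebrand} and Brady \cite{Brady}. Ford \cite{Ford} and Ford and Maynard \cite{FM} construct sequences with prescribed divisor statistics from functions of the logarithmic prime sizes, in order to limit the detection of primes. Our passage from partitions to integers is in the same spirit. The discrete model is the familiar analogy between prime factors and cycles of permutations \cite{ABT}.

\paragraph{Moment ambiguity.}
Cristi et al.\ \cite{CRZ} obtain moment-equivalent laws by splitting a weight sequence into residue classes, and they defeat randomized prices by averaging over disjoint scales. Both steps have analogues here. In our setting the split modulo two is Selberg's example, and averaging over scales is what lets us move its two-part configurations at negligible cost. Their separators are explicit and one-dimensional. Ours is multivariate and comes from duality, and none of their theorems is used in the proof.

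\subsection{Organization}

Section~\ref{sec:prelim} defines $\Lambda_r$ and the partition model. Section~\ref{sec:framework} states the separator and the rigidity estimate. Section~\ref{sec:sieve} deduces the results on almost primes. Section~\ref{sec:proofs} contains the deferred proofs, and Section~\ref{sec:remarks} concludes.

\section{Preliminaries}\label{sec:prelim}

We write $f_\pm=\max\{\pm f,0\}$, and $\omega(n)$ for the number of distinct prime factors of $n$. Constants in $\ll$ and $O(\cdot)$ are absolute unless a subscript says otherwise. Ranges of parts and sizes consist of integers.

\subsection{Background on the Weighted Sieve}

\begin{definition}
A family of finitely supported weights $a_n\ge0$, indexed by $D\to\infty$, has \emph{level of distribution $D$} if, for every $A\ge1$,
\begin{equation}\label{eq:typeI}
\sum_{\substack{d\le D\\ d\text{ squarefree}}}A^{\omega(d)}\Bigl|\sum_{d\mid n}a_n-\frac1d\Bigr|\ll_A(\log D)^{-A}.
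\end{equation}
Let $\Lambda_r$ be the supremum of all $g$ such that every such family supported on squarefree $n\le D^g$ gives positive weight to some $n$ with $\omega(n)\le r$, for all large $D$.
\end{definition}

The usual formulations of the linear sieve allow more general densities and weaker error terms. This can only lower the threshold, so an upper bound for $\Lambda_r$ applies to them as well. Multiplying the weights by $D^{g+2}$ and rounding gives a finite sequence of integers with repetitions, if that form is preferred.

\subsection{Background on Configurations and Their Moments}

A \emph{configuration} $T$ is a finite multiset of positive integers, called \emph{parts}. It has $|T|$ parts, and its \emph{size} $\|T\|$ is their sum. We write $T+R$ for multiset union, $T+j$ for $T+\{j\}$, and $\C(\A)$ for the configurations with all parts in $\A$. If $j$ occurs $k_j$ times in $T$, put
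\[
P(T):=\prod_j\frac1{j^{k_j}k_j!}.
\]
A sum over $S\subseteq T$ runs over all $2^{|T|}$ subsets of the labeled parts. Then
\begin{equation}\label{eq:split}
\sum_TP(T)\sum_{S\subseteq T}f(S,T\setminus S)=\sum_{S,R}P(S)P(R)f(S,R).
\end{equation}
In particular, for a set $Z$ of integers,
\begin{equation}\label{eq:mark}
\sum_{j\in Z}\frac1j\sum_TP(T)f(T+j)=\sum_UP(U)f(U)\cdot\#\{\text{parts of $U$ in $Z$}\}.
\end{equation}

A function $\varphi$ has \emph{level $\ell$} if $\varphi(T)=\sum_{S\subseteq T}\lambda(S)$, where $\lambda(S)=0$ for $\|S\|>\ell$. Such a function ignores parts larger than $\ell$. The function $\varphi(\cdot+j)$ also has level $\ell$, and $\varphi(\cdot+j)-\varphi$ has level $\ell-j$. Define
\[
\E_\A\varphi:=\sum_{S\in\C(\A)}P(S)\lambda(S),
\qquad
N^\epsilon_{y,\A}(f):=\sum_{\substack{T\in\C(\A),\ \|T\|=y\\ |T|\equiv\epsilon\ (\mathrm{mod}\ 2)}}P(T)f(T).
\]
We omit $\A$ when all parts are allowed. We write $N^*_y$ for $N^1_y$ with the one-part configuration $\{y\}$ left out.

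\begin{definition}
A probability law $\nu$ on configurations has \emph{Poisson moments up to level $M$} if $\sum_T\nu(T)\varphi(T)=\E\varphi$ for every $\varphi$ of level $M$. Equivalently, whenever $j_1+\dots+j_k\le M$, the expected number of ordered tuples of distinct labeled parts with values $(j_1,\dots,j_k)$ is $1/(j_1\cdots j_k)$.
\end{definition}

\section{A Moment-Matching Framework for Partitions}\label{sec:framework}

\subsection{The Residue-Class Identity}

Splitting the partitions of $y$ by their number of parts modulo two gives two measures with the same moments. This is the discrete form of Selberg's example.

\begin{lemma}\label{lem:parity}
If $\varphi$ has level $\ell$ and $y\ge\ell+2$, then $N^0_y(\varphi)=N^1_y(\varphi)=\frac12\E\varphi$.
\end{lemma}

\begin{proof}
We have $\sum_R(\pm1)^{|R|}P(R)u^{\|R\|}=(1-u)^{\mp1}$. Hence, for $n\ge2$, the configurations of size $n$ in either parity class have total weight $1/2$. Expand $\varphi$ and apply \eqref{eq:split}.
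\end{proof}

\subsection{The Three-Part Separator}

Adding a part $M+1$ to the even partitions of $M+2$ gives at least three parts, Poisson moments up to level $M$, and size $2M+3$. The next theorem lowers the size by a fixed proportion.

\begin{theorem}\label{thm:separator}
There is $\delta\in(0,1/2)$ such that, for every sufficiently large power of two $M$, some probability law supported on
\[
\G:=\{T:\ |T|\ge3,\ \|T\|\le(2-\delta)M\}
\]
has Poisson moments up to level $M$.
\end{theorem}

The main input concerns upper-bound sieves. If $\varphi\ge0$ has level $s-2$, then Lemma~\ref{lem:parity} gives $\E\varphi\ge2\varphi(\varnothing)/s$, with equality exactly when $N_s^*(\varphi)=0$. The defect below vanishes in this case.

\begin{proposition}\label{prop:rigid}
For every $\eta>0$ there are an integer $k\ge10$ and constants $\rho,C>0$ with the following property. Let $x$ be a sufficiently large power of two, let $t_0=2^{-k}x$, and let $x<s\le2x$. Every function $\varphi$ of level $s-2$ satisfies
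\[
\sum_{t_0\le t\le5t_0/2}\frac{|\varphi(\{t\})|}{t}\le\eta\,2^{-k}\varphi_+(\varnothing)+C\df(\varphi),
\]
where
\[
\df(\varphi):=\sum_{\|U\|\le5s}P(U)\varphi_-(U)+sN^*_s(\varphi_+)+s\sum_{\rho x\le i\le s}\frac1iN_s^*\bigl(\varphi_-(\cdot+i)\bigr).
\]
\end{proposition}

Both results are proved in Section~\ref{sec:proofs}.

\section{Almost-Prime Ambiguity: The Weighted Sieve}\label{sec:sieve}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta_0>0$ such that, for every $r\ge2$, some family with level of distribution $D$ is supported on squarefree integers $n\le D^{r-\delta_0}$ with $\omega(n)\ge r+1$. Consequently, $\Lambda_r\le r-\delta_0$.
\end{theorem}

\begin{proof}
Take $\delta$ from Theorem~\ref{thm:separator} and put $\varepsilon=\delta/8$. Let $M$ be the power of two with $(\log\log D)^2\le M<2(\log\log D)^2$, and let $\nu$ be the corresponding law. Set
\[
V:=\frac{\log D}{(1-\varepsilon)M},\qquad y_0:=\exp(e^{-\gamma}V),
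\]
where $\gamma$ is Euler's constant.

\emph{From parts to primes.} For real $u\ge0$, let $p(u)$ be the prime $p$ with $\sum_{q<p}1/q\le u<\sum_{q\le p}1/q$, the sums being over primes. Thus each prime $p$ occupies an interval of length $1/p$. Starting at $u_1=\sum_{q\le y_0}1/q$, lay down consecutive real intervals $I_1,I_2,\dots$ of lengths $1,1/2,\dots$. Mertens' theorem gives $\log p(u)=Ve^{u-u_1-\gamma}(1+O(1/V))$ for $u\ge u_1$. Hence, for large $D$,
\begin{equation}\label{eq:bins}
\Bigl|\frac{\log p(u)}{V}-j\Bigr|\le2\qquad(u\in I_j,\ j\le2M),
\end{equation}
and $p(u)>D$ on all later intervals.

Draw $T$ from $\nu$. For each part $j$, independently draw $u$ uniformly from $I_j$, and let $b$ be the product of the resulting primes $p(u)$. Independently, form a squarefree integer $a$ by including each prime $p\le y_0$ with probability $1/p$. Fix a product $Q$ of $r-2$ distinct primes in $(D,2D]$. Let $\mathcal B$ be the event that $|T|>\varepsilon M/2$, or $a>D^\varepsilon$, or $bQ$ is not squarefree. Define
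\[
a_n:=\Pr(abQ=n\text{ and $\mathcal B$ does not occur}).
\]
Outside $\mathcal B$, the integer $abQ$ is squarefree and has at least $r+1$ prime factors. By \eqref{eq:bins},
\[
\frac{\log(ab)}{\log D}\le\varepsilon+\frac{2-\delta+\varepsilon}{1-\varepsilon}\le2-\frac\delta2.
\]
So the support is as claimed with $\delta_0=\delta/3$, once $D$ is large.

\emph{The exceptional event.} The $\lfloor|T|/2\rfloor$ smallest parts of $T$ have sum at most $M$. For fixed $B\ge1$, moment matching therefore bounds the expectation of $(1+B)^{\lfloor|T|/2\rfloor}$ by
\[
\sum_{\|S\|\le M}P(S)B^{|S|}\le(eM)^B.
\]
It follows that $B^{\omega(a)+|T|}$ has expectation at most $(\log D)^{O_B(1)}$, and that $\Pr(|T|>\varepsilon M/2)\le M^{O(1)}e^{-\varepsilon M/2}$. The expectation of $a^{1/\log y_0}$ is $O(1)$, so $\Pr(a>D^\varepsilon)\ll e^{-\varepsilon M}$. Each part produces any given prime with probability at most $2M/y_0$, so a repeated prime has probability $O_r(M^3/y_0)$. Thus $\Pr(\mathcal B)$ is smaller than every fixed power of $1/\log D$.

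\emph{Divisor statistics.} Write a squarefree $d\le D$ as $d_1p_1\cdots p_h$, where $p_1,\dots,p_h$ are its prime factors above $y_0$. Let $X_d$ be $\mathbf 1_{d_1\mid a}$ times the number of ordered tuples of parts that produce $(p_1,\dots,p_h)$. Outside $\mathcal B$ we have $X_d=\mathbf 1_{d\mid abQ}$.

If $h\le\varepsilon M/2$, then \eqref{eq:bins} shows that every tuple that can contribute has sum at most $(1-\varepsilon)M+2h\le M$. Moment matching and $|I_j|=1/j$ then show that $X_d$ has expectation exactly $1/d$. The total contribution of these $d$ to \eqref{eq:typeI} is at most the expectation of $(1+A)^{\omega(a)+|T|}\mathbf 1_{\mathcal B}$, which is acceptable by Cauchy--Schwarz. If $h>\varepsilon M/2$, then $d$ divides no integer in the support. These $d$ contribute at most
\[
e^{-\varepsilon M/2}\prod_{p\le D}(1+eA/p)\le e^{-\varepsilon M/2}(\log D)^{O_A(1)}.
\]
This proves \eqref{eq:typeI}.
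\end{proof}

\begin{corollary}\label{cor:half}
There is $\vartheta>1/2$ and a family of nonnegative weights on the integers $n\le X$, with level of distribution $X^\vartheta$, that vanishes on all integers with at most two prime factors.
\end{corollary}

\begin{proof}
Take $r=2$ and $\vartheta=1/(2-\delta_0)$ in Theorem~\ref{thm:main}.
\end{proof}

\section{Proofs of the Constructions}\label{sec:proofs}

We first extend Lemma~\ref{lem:parity} to restricted sets of parts. We then prove the rigidity estimate and deduce the separator.

\subsection{Moment Matching with Small Parts Removed}

For fixed $s$ and a set $\A$ with finite complement, define the normalized mean
\[
\mu_\A(\varphi):=s\exp\Bigl(-\sum_{j\notin\A}\frac1j\Bigr)\E_\A\varphi.
\]

\begin{lemma}\label{lem:rough}
Let $2\le z_*\le z\le s$ be integers and suppose $(z,\infty)\subseteq\A\subseteq[z_*,\infty)$. If $\varphi$ has level $\ell\le s$, $K\ge1$, and $y\ge\ell+Kz$, then for either parity $\epsilon$,
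\[
\bigl|2sN^\epsilon_{y,\A}(\varphi)-\mu_\A(\varphi)\bigr|\ll\Bigl(\frac s{z_*}\Bigr)^2e^{-K}\sum_{T\in\C(\A),\ \|T\|\le s}P(T)|\varphi(T)|.
\]
\end{lemma}

\begin{proof}
Put $c=\exp(-\sum_{j\notin\A}1/j)\le1/z_*$, and define $h_n^\pm$ by
\[
\sum_nh_n^\pm u^n:=\sum_{R\in\C(\A)}(\pm1)^{|R|}P(R)u^{\|R\|}=(1-u)^{\mp1}\exp\Bigl(\mp\sum_{j\notin\A}\frac{u^j}j\Bigr).
\]
Differentiation gives $nh_n^\pm=\pm\sum_{j\in\A,\,j\le n}h^\pm_{n-j}$. By induction, $|h_n^-|\le h_n^+\le1/z_*$ for $n\ge1$.

Let $f_n$ be either $h_n^+-c$ or $h_n^-$. Its generating function is entire. For $n>z$ the recurrence reads
\[
\pm nf_n=\sum_{i<n}f_i-\sum_{j\notin\A}f_{n-j}+\text{constant}.
\]
Letting $n\to\infty$ identifies the constant as $-\sum_if_i$. Hence $n|f_n|\le\sum_{i\ge n-z}|f_i|$. If $F=\sup_{n\ge1}|f_n|e^{n/z}$, which is finite, this gives $|f_n|e^{n/z}\le F/2$ for $n\ge12z$. Therefore $F\le e^{12}/z_*$.

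By \eqref{eq:split}, the difference in the statement is $O\bigl((s/z_*)e^{-K}\sum_{S\in\C(\A)}P(S)|\lambda(S)|\bigr)$. Finally, $|\lambda(S)|\le\sum_{T\subseteq S}|\varphi(T)|$ by M\"obius inversion. Another use of \eqref{eq:split}, together with $\exp(\sum_{z_*\le j\le s}1/j)\ll s/z_*$, completes the proof.
\end{proof}

\subsection{Proof of the Rigidity Estimate}

\subsubsection{Scales and Error Terms}

Let $J$ be a large power of four. Put $z_j=xJ^{-10j}$, $t_0=z_{J+1}$, and $z_*=\rho x=z_{J+2}$. This defines $k$ and $\rho$ in terms of $J$. Set
\[
Z_{J+1}:=[t_0,5t_0/2],\qquad Z_j:=[z_j,3z_j/2]\quad(\sqrt J\le j\le J).
\]
Starting from $\A_{J+2}:=[z_*,\infty)$, remove these ranges one at a time, smallest first: $\A_j:=\A_{j+1}\setminus Z_j$.

Fix $t\in Z_{J+1}$ and write $\chi=\varphi(\cdot+t)$, a function of level $s$. Define
\begin{align*}
m(\A)&:=\sum_{U\in\C(\A),\ 3s<\|U\|\le4s}P(U)|\chi(U)|,\\
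d_t&:=\sum_{\|U\|\le4s}P(U)\chi_-(U)+sN^0_{s-t}(\chi_+)+s\sum_{z_*\le i\le s}\frac1iN^0_{s-t}\bigl(\chi_-(\cdot+i)\bigr).
\end{align*}
A configuration of size at most $5s$ has $O_J(1)$ parts in $Z_{J+1}$. Thus \eqref{eq:mark} gives
\begin{equation}\label{eq:dt}
\sum_{t\in Z_{J+1}}d_t/t\ll_J\df(\varphi).
\end{equation}

If $\|U\|\le2s$, there are $s$ ways to add one part to $U$ and reach a size in $(3s,4s]$. The added part lies in $(s,4s]$, so it does not change $\chi$, and the result has at most three parts above $s$. By \eqref{eq:mark}, for each $\A=\A_j$,
\begin{equation}\label{eq:interior}
\sum_{U\in\C(\A),\ \|U\|\le2s}P(U)|\chi(U)|\le12\,m(\A).
\end{equation}
The same holds if both sides are restricted to configurations with a given number of parts in some $Z_i$.

We collect errors in the quantity
\[
E:=e^{-J}m(\A_{J+1})+C_Jd_t,
\]
where $C_J$ is sufficiently large. They arise in two ways.
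\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item We apply Lemma~\ref{lem:rough} with $K=J^2$. In each application, the sum in its error term is $O(m(\A_{J+1}))$ by \eqref{eq:interior}. Since $(s/z_*)^2e^{-J^2}\le e^{-J}$, the error is $O(E)$.
\item Call a sum $\sum_{\|U\|\le4s}c(U)\chi(U)$ \emph{diffuse} if $0\le c(U)\ll_JP(U)$. Replacing $\chi$ by $|\chi|$ changes a diffuse sum by $O(E)$.
\end{enumerate}
The following bound supplies diffuseness. Let $Z$ be one of the ranges above, let $z=\min Z$, and let $\sigma=\sum_{i\in Z}1/i$, so that $0.4<\sigma<0.92$. For $h\ge1$ and every $n$,
\begin{equation}\label{eq:density}
\sum_{R\in\C(Z),\ |R|=h,\ \|R\|=n}P(R)\le\frac{\sigma^{h-1}}{z\,h!}.
\end{equation}
Indeed, after ordering the parts, the last one is determined by the others.

\subsubsection{The Gain at One Scale}

When $d_t=0$, the function $\chi$ vanishes on the even partitions of $s-t$. We show that this forces part of its mass onto configurations that meet $Z_j$.

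\begin{lemma}\label{lem:gain}
There is an absolute $c>0$ such that $(1+c/j)\,m(\A_j)\le m(\A_{j+1})+E$ for $\sqrt J\le j\le J$.
\end{lemma}

\begin{proof}
Write $\A=\A_{j+1}$, $\A'=\A_j$, $Z=Z_j$, $z=z_j$, and $\sigma=\sum_{i\in Z}1/i$. Put $b=3J^2z_{j+1}=3J^{-8}z$, so that $t\le b$. Lemma~\ref{lem:rough} applies on $\A$ whenever $y$ exceeds the level by at least $b$. Let $m_h$ be the contribution to $m(\A)$ from configurations with exactly $h$ parts in $Z$. Then $m_0=m(\A')$, and it suffices to prove
\begin{equation}\label{eq:goal}
m_0\ll j\,(m_1+m_2+E).
\end{equation}

\emph{Step 1: finite differences.} For $h=0,1,2$, define $\chi_h(T)$ as follows. Delete from $T$ all parts in $Z$, add $h$ independent parts drawn from $Z$ with probabilities $1/(\sigma i)$, and take the expected value of $\chi$. Each $\chi_h$ has level $s$. The difference $\chi_1-\chi_0$ has level $s-z$, and $\chi_2-2\chi_1+\chi_0$ has level $s-2z$. Put
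\[
F_h^\epsilon(y):=2se^{-\sigma}N^\epsilon_{y,\A}(\chi_h),\qquad \mu_h:=e^{-\sigma}\mu_\A(\chi_h)=\mu_{\A'}(\chi_h).
\]
Applying (E2), and then (E1) on $\A'$ at each size, gives $m_h=\sigma^h\mu_h/h!+O(E)$. Applying (E1) on $\A$ gives
\begin{align}
F_1^\epsilon(y)&=\mu_1+O(E)&&(y\ge s+b),\label{eq:d0}\\
(F_1^\epsilon-F_0^\epsilon)(y)&=\mu_1-\mu_0+O(E)&&(y\ge s+b-z),\label{eq:d1}\\
(F_2^\epsilon-2F_1^\epsilon+F_0^\epsilon)(y)&=\mu_2-2\mu_1+\mu_0+O(E)&&(y\ge s+b-2z).\label{eq:d2}
\end{align}

Let $y_*=s-t$. In $F_1^0(y_*)$, the terms where $T$ has no part in $Z$ contribute at least $-O(d_t)$, by the third term of $d_t$. The other terms form a diffuse sum by \eqref{eq:density}. Hence $F_1^0(y_*)\ge-O(E)$.

In $F_0^0(y_*)$, the terms with no part in $Z$ contribute at most $O(d_t)$, by the second term of $d_t$. In the other terms we replace $\chi$ by $|\chi|$ and count $T$ once for each of its parts in $Z$. The sums $\sum_{i\in Z}F_h^1(y_*-i)/i$ are diffuse, again by \eqref{eq:density}. So \eqref{eq:d1} and \eqref{eq:mark} give
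\[
\mu_0-\mu_1\le F_0^0(y_*)+O(E)\le\sum_{i\in Z}\frac{F_0^1(y_*-i)}i+O(E).
\]
We may use \eqref{eq:d2} at $y_*-i$, and the sum involving $F_2^1$ is at least $-O(E)$. Therefore
\[
\mu_0-\mu_1\le\sigma(\mu_2-2\mu_1+\mu_0)+2\sum_{i\in Z}\frac{F_1^1(y_*-i)}i+O(E).
\]
To express the last sum, define nonnegative functions
\begin{gather*}
a(y):=s\sum_{i\in Z}\frac1i\sum_{T\in\C(\A'),\ \|T\|=y}P(T)|\chi(T+i)|,\\
B(y):=\sum_{R\in\C(Z)}P(R)\,a(y-\|R\|),\qquad \overline B(y):=\sum_{i\in Z}\frac{B(y-i)}i.
\end{gather*}
Since $\sigma<0.92$, we have proved
\begin{equation}\label{eq:step1}
m_0\ll m_1+m_2+\overline B(y_*)+E.
\end{equation}

\emph{Step 2: bounding $\overline B(y_*)$.} Write $m'=m_1+E$. By (E2) and \eqref{eq:d0},
\begin{equation}\label{eq:window}
\text{$B$ has average $O(m')$ on every interval of length at least $b$ in $[s+b,3s/2]$.}
\end{equation}
The restricted form of \eqref{eq:interior} gives $\sum_{y\le3s/2}a(y)\ll sm_1$. Let $q=22j$. Since $j\ge\sqrt J$, we have $q!\ge j^{22j}\ge J^{11j}\ge s/z$. By \eqref{eq:mark}, $\overline B(y)=\sum_{R\in\C(Z)}P(R)|R|\,a(y-\|R\|)$. Splitting at $|R|=q$ and using \eqref{eq:density} for the tail, we obtain
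\begin{equation}\label{eq:shift}
\overline B(y)\le qB(y)+O(m_1)\qquad(y\le3s/2).
\end{equation}

Set $U_h=z^{-1}\sum_{s+z-hz\le y\le s+3z}B(y)$. Then $U_0\ll m'$ by \eqref{eq:window}. Sum \eqref{eq:shift} over the range defining $U_h$. On the left, every $B(y)$ with $s-hz\le y\le s+z$ appears with coefficient $\sigma$. Hence $U_{h+1}\ll qU_h+m'$ for $h\le4$, and $U_5\ll q^5m'$.

By \eqref{eq:window}, choose $y_1\in[s+b,s+2b]$ and $y_2\in[s+z,s+z+b]$ with $B(y_1),B(y_2)\ll m'$. The set $I=(y_*-Z)\setminus(y_1-Z)$ has at most $3b$ elements, each equal to $s-3z/2+O(b)$. Since $B\le a+\overline B$,
\[
\overline B(y_*)\ll\overline B(y_1)+\frac1z\sum_{y\in I}a(y)+\frac1z\sum_{y\in I}\overline B(y).
\]
The first term is $O(qm')$ by \eqref{eq:shift}. For $y\in I$, the two-part configurations in $\C(Z)$ of size $y_2-y=5z/2+O(b)$ have total weight $\gg1/z$. So the second term is $O(B(y_2))=O(m')$. The third is $O((b/z)U_5)=O(J^{-3}m')$. Thus $\overline B(y_*)\ll jm'$, and \eqref{eq:step1} gives \eqref{eq:goal}.
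\end{proof}

\subsubsection{Finishing the Proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
We may assume $c\le1$. By \eqref{eq:interior} and repeated use of Lemma~\ref{lem:gain},
\begin{equation}\label{eq:iterate}
|\varphi(\{t\})|=|\chi(\varnothing)|\le12\,m(\A_{\sqrt J})\ll J^{-c/2}m(\A_{J+1})+O_J(d_t).
\end{equation}

To bound $m(\A_{J+1})$, now take $Z=Z_{J+1}$, $\A=\A_{J+2}$, and $\A'=\A_{J+1}$, and define $\sigma$ and $\chi_0$ as before. The indicator that $T$ has no part in $Z$ is at least one minus the number of such parts. Hence
\[
N^0_{y,\A'}(|\chi|)\ge N^0_{y,\A}(|\chi_0|)-\sum_{i\in Z}\frac1iN^1_{y-i,\A}(|\chi_0|).
\]
Multiply by $2s$ and average over $s+3t_0<y\le s+4t_0$. The averages on the right are diffuse, and all their sizes exceed $s+J^2z_*$. By (E1) and (E2), the right side becomes
\[
(1-\sigma)\mu_\A(\chi_0)+O(E)=(1-\sigma)e^\sigma m(\A')+O(E).
\]
For large $J$ we can absorb the term $e^{-J}m(\A')$ in $E$, so
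\[
m(\A_{J+1})\ll\frac s{t_0}\sum_{s+3t_0<y\le s+4t_0}N^0_{y,\A'}(|\chi|)+O_J(d_t).
\]
A configuration $T$ counted here has no part in $Z$, so $T+t$ determines $t$. Also, $T+t$ has an odd number of parts, at least three. Summing over $t$ with weight $1/t$ and using \eqref{eq:dt} and \eqref{eq:iterate}, we get
\[
\sum_{t\in Z}\frac{|\varphi(\{t\})|}t\ll J^{-c/2}\frac s{t_0}\sum_{s<y\le s+7t_0}N_y^*(|\varphi|)+O_J(\df(\varphi)).
\]
For $y\ge s$ we have $\varphi(\{y\})=\varphi(\varnothing)$, so Lemma~\ref{lem:parity} gives
\[
N_y^*(\varphi)=N_s^*(\varphi)+\varphi(\varnothing)\Bigl(\frac1s-\frac1y\Bigr).
\]
Since $|\varphi|=\varphi+2\varphi_-$, the preceding bound is
\[
O\Bigl(J^{-c/2}\,\frac{t_0}{s}\,\varphi_+(\varnothing)\Bigr)+O_J(\df(\varphi)).
\]
Choosing $J$ large in terms of $\eta$ proves the proposition.
\end{proof}

\subsection{Proof of the Three-Part Separator}

By Farkas' lemma, Theorem~\ref{thm:separator} holds unless there is a function $\theta$ of level $M$ with
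\begin{equation}\label{eq:dual}
\theta\le0\text{ on }\G,\qquad\E\theta>0.
\end{equation}
We assume \eqref{eq:dual} and derive a contradiction. The constants are chosen in this order: a small $\eta$, which fixes $k,\rho,C$ in Proposition~\ref{prop:rigid}; a large $L$; and $\delta=e^{-5L}$. Then $M$ is any sufficiently large power of two. Put
\[
Y=M+2,\qquad\Delta=\lceil\delta M\rceil+4,\qquad t_1=\lfloor e^{-L}M\rfloor,\qquad x=M/128,\qquad t_0=2^{-k}x.
\]
For large $L$ we have $\Delta<t_1<t_0/4$.

\subsubsection{Inequalities from Test Configurations}

For $1\le s,t\le Y/2$, define
\[
\varphi_s(T):=\theta(T)-\theta\bigl(T+(Y-s)\bigr),\qquad v(s):=\varphi_s(\varnothing),\qquad w(t):=\theta(\{t\}).
\]
The function $\varphi_s$ has level $s-2$. In particular, $\psi(t):=\theta(\{t,Y-t\})=w(t)-v(t)$. Let $\Sl$ be $Y$ times the sum of $P(T)|\theta(T)|$ over the partitions of $Y$ with an even number of parts, at least four. These partitions lie in $\G$. So Lemma~\ref{lem:parity} and \eqref{eq:dual} give
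\begin{equation}\label{eq:base}
\Sl<\sum_{t\le Y/2}c_t\frac{\psi(t)}t,\qquad c_t:=tY\,P(\{t,Y-t\})\in[1,2].
\end{equation}

\begin{lemma}\label{lem:tests}
There are numbers $\beta(T)\ge0$ for $\|T\|<M/10$, and $\xi(s)\ge0$ for $s<M/10$, such that $\sum_TP(T)\beta(T)\ll\Sl$, $\sum_s\xi(s)/s\le\Sl$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item $w(t)\le v(s)+v(s')$ if $s,s'\le t\le Y/2$ and $s+s'\ge t+\Delta$.
\item $\varphi_s(\{t\})\ge w(t)$ if $t+\Delta\le s$.
\item $\varphi_s(T)\ge-\beta(T)$ if $\Delta\le s<M/10$ and $\|T\|<M/10$.
\item $sN_s^*((\varphi_s)_+)\le\xi(s)$ if $s<M/10$.
\item $\sum_{\Delta\le s<M/10}N_s^*(|\theta|)\ll\Sl$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the configuration $\{t,Y-s,Y-s'\}$ lies in $\G$, and $\theta$ takes the value $w(t)-v(s)-v(s')$ on it. For (ii), use $\{t,Y-s,M+1\}\in\G$, where $\theta$ takes the value $w(t)-\varphi_s(\{t\})$.

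For (iii), consider all $R$ of size $Y-\|T\|$ with every part at least $M/10$, with $|R|\in\{4,5\}$, and with $|R|\equiv|T|\pmod2$. Their total $P$-weight is $\gg1/M$. Let $\beta(T)$ be the $P$-weighted average of $|\theta(T+R)|$. The union $T+R$ determines $T$ and $R$, so $\sum_TP(T)\beta(T)\ll\Sl$. Since $T+R+(Y-s)\in\G$, we have $\varphi_s(T)=\varphi_s(T+R)\ge\theta(T+R)$. Averaging over $R$ proves (iii).

Put $\xi(s)=sN_s^*(|\theta(\cdot+(Y-s))|)$. Then $\sum_s\xi(s)/s\le\Sl$. Every $T$ counted by $N_s^*$ lies in $\G$, so $\theta(T)\le0$, which gives (iv). For such $T$ and $s\ge\Delta$, part (iii) gives $|\theta(T)|\le\beta(T)+|\theta(T+(Y-s))|$. Summing proves (v).
\end{proof}

\subsubsection{Averaging over Scales}

Define
\[
W:=\sum_{t\le Y/2}\frac{w_+(t)}t,\qquad W_1:=\sum_{t\le t_1}\frac{w_+(t)}t,\qquad\D:=\frac\Sl2+\sum_{t_1<t\le Y/2}\frac{|\psi(t)|}t.
\]
The next lemma says that $\theta$ is almost exact on the parity example.

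\begin{lemma}\label{lem:scales}
For large $L$, we have $W>0$ and $\D\ll W/L$. Moreover,
\begin{equation}\label{eq:low}
\sum_{t\le x/2}\frac{w_+(t)}t\ll\frac1x\sum_{x<s\le2x}w_+(s)+\D.
\end{equation}
\end{lemma}

\begin{proof}
Fix $s\le t_1$. Consider the triples $T=\{i_1,i_2,i_3\}$ with
\[
s<i_1\le2s<i_2\le M/100,\qquad M/20\le\|T\|<M/10.
\]
Their total $P$-weight is $\gg L$. For each of them, $T+(Y-s)\in\G$, so $v(s)=\varphi_s(T)\ge\theta(T)$. A given triple occurs only for $i_1/2\le s<i_1$, where $i_1$ is its smallest part. Hence Lemma~\ref{lem:tests}(v) gives
\[
\sum_{s\le t_1}\frac{v_-(s)}s\ll\frac{\Sl}{L}.
\]

Let $v_*=\min_{\Delta\le s\le t_1}v_+(s)$. Lemma~\ref{lem:tests}(i) with $s=t$ gives $\psi(t)\le v_*$ for $t>t_1$. Since $\sum_{\Delta\le s\le t_1}1/s\ge3L$ and $\sum_{t_1<t\le Y/2}1/t\le L$,
\[
\sum_{s\le t_1}\frac{v_+(s)}s\ge3Lv_*\ge3\sum_{t_1<t\le Y/2}\frac{\psi_+(t)}t.
\]
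Inserting both estimates into \eqref{eq:base}, we find
\[
\Sl<2W_1+O(\Sl/L)-\sum_{t_1<t\le Y/2}\frac{|\psi(t)|}t.
\]
Thus $\D<2W_1$ for large $L$. In particular, $W\ge W_1>0$.

Now let $2t_1\le s\le M/40$ and $2s<y\le3s$. On configurations of size $y$, the function $\varphi_s+\beta$ is nonnegative. By Lemma~\ref{lem:tests}(ii), it is at least $w_+(t)$ on $\{t,y-t\}$ when $t\le s/2$. Also,
\[
sN_y^0(\varphi_s)=sN_s^1(\varphi_s)\le v(s)+\xi(s)
\]
by Lemmas~\ref{lem:parity} and~\ref{lem:tests}(iv). Summing over $y$ and using $v=w-\psi$ gives
\begin{equation}\label{eq:onescale}
\sum_{t\le s/2}\frac{w_+(t)}t\ll w_+(s)+|\psi(s)|+\xi(s)+\sum_{2s<\|T\|\le3s}P(T)\beta(T).
\end{equation}
Averaging over $x<s\le2x$ proves \eqref{eq:low}. If we instead sum \eqref{eq:onescale} over the whole range of $s$ with weight $1/s$, each $T$ receives total weight $O(1)$. This gives $LW_1\ll W+\D$. Together with $\D<2W_1$, it yields $\D\ll W/L$.
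\end{proof}

\subsubsection{Finishing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:separator}]
We compare $w$ at the scales $t_0$ and $x$. For $0\le i\le k+6$, put
\[
G:=\sum_{t_0\le t\le5t_0/2}\frac{w_+(t)}t,\qquad
\overline w_i:=\frac1{2^it_0}\sum_{\substack{2^it_0<t\le2^{i+1}t_0\\ t\le Y/2}}w_+(t).
\]

Let $f(t)=\lceil(t+\Delta)/2\rceil$. For $t\ge\Delta$, Lemma~\ref{lem:tests}(i) gives $w(t)\le2v(f(t))$, so
\[
w_+(t)\le2w_+(f(t))+2|\psi(f(t))|.
\]
The $i$-th iterate of $f$ is $t\mapsto\Delta+\lceil(t-\Delta)/2^i\rceil$. It maps the range defining $\overline w_i$ into $[t_0,5t_0/2]$ and is at most $2^i$-to-one. All intermediate values exceed $t_1$. Therefore
\begin{equation}\label{eq:doubling}
\overline w_i\le\tfrac52\,2^iG+O_\eta(\D).
\end{equation}

Next, apply Proposition~\ref{prop:rigid} to $\varphi_s$ and average over $x<s\le2x$. By Lemma~\ref{lem:tests}(ii), its left side is at least $G$. Since $5s<M/10$, Lemma~\ref{lem:tests}(iii) and (iv) show that the first two terms of $\df(\varphi_s)$ have average $O(\Sl)$. The average of the third term is at most
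\[
2\sum_{\rho x\le i\le2x}\frac1i\sum_{\|T\|\le2x}P(T)\beta(T+i)\ll_\eta\Sl,
\]
by \eqref{eq:mark}, because $T+i$ has at most $4/\rho$ parts of size at least $\rho x$. The average of $v_+(s)$ is at most $\overline w_k+O(\D)$. Hence, using \eqref{eq:doubling},
\[
G\le\eta\,2^{-k}\overline w_k+O_\eta(\D)\le\tfrac52\eta\,G+O_\eta(\D).
\]
Fix $\eta=1/5$. Then $G\ll\D$, with a constant independent of $L$ and $M$. By \eqref{eq:doubling}, $\overline w_i\ll\D$ for $0\le i\le k+6$. These ranges cover $(t_0,Y/2]$, and \eqref{eq:low} covers the smaller values of $t$. Consequently
\[
W\ll\D\ll W/L.
\]
For sufficiently large $L$ this contradicts $W>0$. So no $\theta$ satisfies \eqref{eq:dual}, and the theorem follows.
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

Together with Greaves's bound, Theorem~\ref{thm:main} gives $\delta_0\le r-\Lambda_r<1/8$ for every $r\ge2$. Some of the loss in the weighted sieve is therefore forced by the available information, whatever weights are used. The constant $\delta_0$ is effective but very small, and we have not computed it. The exact value of $\Lambda_r$ remains open. Our sequences carry weights, as the sieve axioms allow; we have not addressed whether the same barrier is realized by sets of distinct integers.

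\end{document}
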